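\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\def\bbz{\mathbb{Z}}
\def\bbq{\mathbb{Q}}
\def\bbe{\mathbb{E}}
\def\ocal{\mathcal{O}}
\def\ncal{\mathcal{N}}
\def\lcal{\mathcal{L}}
\def\pfr{\mathfrak{p}}
\def\f{\mathfrak{f}}
\def\vare{\varepsilon}
\def\tv{\mathsf{t}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator\gr{gr}

\begin{document}
\title{Sharp sum-product phenomena: non-Archimedean local field case.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We find the least Hausdorff dimension of an $(s,t)$-Furstenberg set in the plane over an arbitrary non-Archimedean local field $K$. The answer depends on $K$ only through the indices of its closed subfields. At a finite level this gives the optimal projection theorem and the exact threshold for scalar-sum expansion in $\ocal/\pfr^N\ocal$.
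\end{abstract}
\maketitle

\section{Introduction}
\subsection{Quantitative sum-product phenomena and the role of subfields.}\label{ss:intro}
Let $K$ be a non-Archimedean local field with ring of integers $\ocal$, uniformizer $\pfr$, and residue field $\f$ of characteristic $p$. We give $\pfr^n\ocal$ the diameter $|\f|^{-n}$. Then $K$ has Hausdorff dimension $1$, and a closed subfield of index $n$ has dimension $1/n$.

A subset of $\ocal/\pfr^N\ocal$ that is spread out at all scales should grow under sums and products until a subfield stops it. For finite extensions of $\bbq_p$ this was proved by Bourgain in the appendix of \cite{BG} and, uniformly in $p$, by Salehi Golsefidy \cite{SG}; O'Regan \cite{OR} proved a corresponding projection theorem. These results give some positive exponent of growth. They do not say what the true exponent is, or by how much a subfield can lower it.

The quantitative question is usually posed in terms of incidences. For $0<s\le 1$ and $0<t\le 2$, a set $E\subseteq K^2$ is an {\em $(s,t)$-Furstenberg set} if there is a family of lines of dimension at least $t$, each of which meets $E$ in a set of dimension at least $s$. In the real plane Wolff \cite{Wo} asked how small such a set can be. Orponen and Shmerkin \cite{OS2} and Ren and Wang \cite{RW} showed that the least dimension is
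\be\label{e:real}
s+\min\{t,(s+t)/2,1\}.
\ee
Shen \cite{Sh}, completing work with Ren \cite{RS}, proved \eqref{e:real} over $\bbq_p$. The analogue over prime fields is due to Lewko \cite{Le} and to Miao and Xie \cite{MX}.

Over every other non-Archimedean local field, \eqref{e:real} fails for some $(s,t)$. Suppose $K=F(\theta)$ has degree $n>1$ over a closed subfield $F$, and let
\be\label{e:Va}
V_a:=F+F\theta+\cdots+F\theta^{a-1}.
\ee
Then $V_aV_j\subseteq V_{a+j-1}$. So each line with slope in $V_j$ and intercept in $V_{a+j-1}$ meets $V_a\times V_{a+j-1}$ in a set of dimension $a/n$. In positive characteristic such examples exist for every $n$. We prove that they account for the whole failure of \eqref{e:real}, and so we obtain the sharp exponent for every $K$.

\subsection{Main results.}
Let $\ncal(K)$ be the set of finite indices $[K:F]$ of closed subfields $F$ of $K$. It is a set of divisors of $[K:\bbq_p]$ in characteristic zero, and it contains every positive integer in characteristic $p$. Put
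\[
\chi_K(s,t):=\min\Big\{t,\ \frac{s+t}{2},\ \inf_{n\in\ncal(K)}\ \min_{1\le j\le n}\ \max\Big(\frac{\lceil ns\rceil+j-1}{n},\ t-\frac jn\Big)\Big\}.
\]
The term $n=1$ equals $1$.

\begin{thm}\label{t:main}
Let $K$ be any non-Archimedean local field, $0<s\le1$, and $0<t\le2$. The least Hausdorff dimension of an $(s,t)$-Furstenberg set in $K^2$ is $s+\chi_K(s,t)$.
\end{thm}

For $K=\bbq_p$ this is Shen's theorem, with a different proof. We know of no other non-Archimedean local field for which the answer was known. In positive characteristic it is a discontinuous function of $s$, already in the classical case $t=1$.

\begin{cor}\label{c:stair}
Suppose $K$ has positive characteristic and $0<s<1$. Let $m:=\lceil 1/(1-s)\rceil$. The least dimension of an $(s,1)$-Furstenberg set in $K^2$ is $s+1-1/m$.
\end{cor}
\begin{proof}
The term $(n,j)=(m,1)$ equals $1-1/m$, and $(s+1)/2\ge 1-1/m$. Suppose some term $(n,j)$ is smaller, and put $a:=\lceil ns\rceil$ and $r:=\lfloor n/m\rfloor$. The integers $j$ and $n-a-j+1$ both exceed $n/m$, so $n-a\ge 2r+1$. Also $n-a\le n(1-s)<n/(m-1)$. Hence $n>(m-1)(2r+1)\ge m(r+1)-1$, which contradicts the definition of $r$.
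\end{proof}

The lower bound in Theorem~\ref{t:main} comes from a statement about the rings $\ocal_N:=\ocal/\pfr^N\ocal$. Call a non-empty subset $X$ of $\ocal_N$ or $\ocal_N^2$ an {\em $(s,\eta)$-set} if, for every $0\le n\le N$, each class modulo $\pfr^n$ contains at most $|\f|^{\eta N-sn}|X|$ of its elements.

\begin{thm}\label{t:discrete}
Given $K,s,t$ and $\vare>0$, there is $\eta>0$ such that the following holds for large $N$. Let $\lcal\subseteq\ocal_N^2$ be a $(t,\eta)$-set. For each $(z,c)\in\lcal$ let $X_{z,c}\subseteq\ocal_N$ be an $(s,\eta)$-set with at least $m$ elements. Then
\[
|\{(x,zx+c)\mid (z,c)\in\lcal,\ x\in X_{z,c}\}|\ \ge\ m\,|\f|^{(\chi_K(s,t)-\vare)N}.
\]
\end{thm}

For $0<s,\mu\le1$ let
\[
\kappa_K(s,\mu):=\min\Big\{s+\mu,\ \inf_{n\in\ncal(K)}\frac{\lceil ns\rceil+\lceil n\mu\rceil-1}{n}\Big\}.
\]
Comparing the definitions term by term gives
\be\label{e:chi-kappa}
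\chi_K(s,t)=\min\Big\{t,\ \inf_{0<\mu\le1}\max\big(\kappa_K(s,\mu),\,t-\mu\big)\Big\}.
\ee
The terms of index $n$ in $\kappa_K$ and $\chi_K$ are at least $s+\mu-1/n$ and $(s+t)/2-1/(2n)$, respectively. So each of the two functions equals one of its terms, and both are non-decreasing and continuous from below in their arguments.

\begin{cor}\label{c:proj}
In the following statements $\eta>0$ is small and $N$ is large in terms of $K$ and the other parameters, and $X\subseteq\ocal_N$ is an $(s,\eta)$-set.
\begin{enumerate}
\item[(a)] {\rm (Projections)} If $\lcal\subseteq\ocal_N^2$ is a $(t,\eta)$-set, then $|\{zx+c\mid(z,c)\in\lcal\}|\ge|\f|^{(\chi_K(s,t)-\vare)N}$ for some $x\in X$.
\item[(b)] {\rm (Scalar-sum expansion)} Suppose $0<\mu\le1$ and $0<\alpha<\kappa_K(s,\mu)$. If $B\subseteq\ocal_N$ is a $(\mu,\eta)$-set and $A\subseteq\ocal_N$ is an $(\alpha,\eta)$-set with $|A|\le|\f|^{(\alpha+\eta)N}$, then $|A+xB|\ge|\f|^{\eta N}|A|$ for some $x\in X$.
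\end{enumerate}
\end{cor}
\begin{proof}
For (a), take $X_{z,c}=X$ in Theorem~\ref{t:discrete}. For (b), apply (a) to $B\times A$. By \eqref{e:chi-kappa} and continuity from below, $\chi_K(s,\alpha+\mu)>\alpha$.
\end{proof}

The examples of Section~\ref{ss:examples} show that neither the exponent in (a) nor the threshold in (b) can be improved. Unlike the constants of \cite{SG}, ours depend on $K$, and we leave the following open.

\begin{question}
For $[K:\bbq_p]\le d$, can $\eta$ and the lower bound on $N$ in Theorem~\ref{t:discrete} be chosen in terms of $d,s,t,\vare$ alone?
\end{question}

\subsection{Notation.}
In characteristic $p$ let $\varpi:=\pfr$, and in characteristic zero let $\varpi:=p$. Put $q:=|\ocal/\varpi\ocal|$. Logarithms, entropies $H$, and mutual informations $I$ are taken to base $q$. For $a\in\ocal$, we write $a_n$ for the representative of $a$ modulo $\varpi^n$ in a fixed system of representatives, with $a_0=0$.

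A {\em flag} is a random triple $(x,y,z)\in\ocal^3$. We view it as the point $(x,y)$ on the line with slope $z$ and intercept $c:=y-zx$, and we put $P_n:=(x_n,y_n)$ and $L_n:=(z_n,c_n)$. For discrete random variables, $\iota(X|Y)$ is minus the logarithm of the conditional probability of the observed value of $X$. Random variables that determine each other are identified. For additive subgroups $S,T$ of a ring, $ST$ is the subgroup generated by the products.

\subsection{An outline of the proofs; and some of the auxiliary results.}
\

{\bf Step 1.} {\em A symmetric form of the problem.} The main work is to prove the next theorem, in which points and lines play the same role.

\begin{thm}\label{t:info}
Let $0<s,\mu\le1$ and $\lambda<\kappa_K(s,\mu)$. There is $\eta>0$ such that the following holds for large $N$. Suppose that with probability at least $1-\eta$ a flag satisfies
\[
\iota(x_n|L_N)\ge sn-\eta N\quad\text{and}\quad\iota(z_n|P_N)\ge\mu n-\eta N\qquad\text{for all }0\le n\le N.
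\]
Then $I(P_N;L_N)\ge\lambda N$.
\end{thm}

Theorem~\ref{t:discrete} follows by choosing a suitable range of scales. The superadditivity used for this is an entropy form of the induction on scales in \cite{OS1}.

{\bf Step 2.} {\em From mutual information to products of digits.} Suppose the $u$-th digit of $x$ is undetermined given the line, and the $v$-th digit of $z$ is undetermined given the point. For most such pairs, the law of the $(u+v)$-th digit of $y$ is almost invariant under the products of the corresponding differences. This is a finite version of the commutator argument of Einsiedler and Katok \cite{EK}, and we run it on the phase space boxes of Cohen, Pohoata, and Zakharov \cite{CPZ}. The outcome, Proposition~\ref{p:digits}, bounds $I(P_N;L_N)$ below by the size of a product of two graded groups.

{\bf Step 3.} {\em Estimating the product.} Applying Mann's theorem \cite{Ma} to sets of scales is an idea of Lindenstrauss and Varj\'u; it appears in \cite{SG}, along with the passage to the graded ring $\f[\tv]$. Since subfields matter for us, we need a version of Mann's theorem for subspaces (Theorem~\ref{t:Mann}). Its proof is a generic rank argument. Generic elements were used by Hou, Leung, and Xiang \cite{HLX} in their linear Kneser theorem; see \cite{EL} for the finite-dimensional counterpart of $\kappa_K$.

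{\bf Step 4.} {\em Characteristic zero.} Here $\f[\tv]$ has graded subrings that do not come from subfields of $K$. We remove their influence by one Dyson-type transform, carried out in $K$ before passing to the graded ring. This also handles wild ramification.

\section{A linear version of Mann's theorem.}
Let $E/E_0$ be a finite separable field extension. For an $E_0$-subspace $S$ of $E[\tv]/(\tv^N)$ and $n\le N$, let $S_{<n}$ be its image in $E[\tv]/(\tv^n)$. Dimensions in this section are over $E_0$.

\begin{thm}\label{t:Mann}
Suppose $E_0$ is finite or has characteristic zero. Let $S,T$ be $E_0$-subspaces of $E[\tv]/(\tv^N)$, each containing a unit. Suppose that for all $1\le n\le N$ and all intermediate fields $E_0\subseteq F\subseteq E$,
\be\label{e:Mann}
\max\big\{\dim (FS)_{<n}+\dim (FT)_{<n}-[F:E_0],\ \dim S_{<n}\big\}\ge\lambda n.
\ee
Then $\dim ST\ge\lambda N$. If $E_0$ is infinite, there are units $\sigma\in S$ and $\tau\in T$ with $\dim(S\tau+\sigma T)\ge\lambda N$.
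\end{thm}
\begin{proof}
If $E_0$ is finite, we extend scalars to a rational function field over $E_0$. This preserves dimensions and, as $E/E_0$ is Galois, the lattice of intermediate fields. So we assume that $E_0$ is infinite.

{\bf Step 1.} (A generic pair) For $(\sigma,\tau)\in FS\times FT$ consider the $F$-linear map
\[
\phi_{\sigma,\tau}:FS\times FT\to E[\tv]/(\tv^n),\qquad (a,b)\mapsto a\tau+\sigma b .
\]
Its rank is maximal off the zero set of some non-zero polynomial in $(\sigma,\tau)$. That polynomial does not vanish identically on $S\times T$, which is the span over an infinite field of a set containing an $F$-basis. There are finitely many pairs $(F,n)$. So we can fix units $\sigma\in S$, $\tau\in T$ at which all these ranks are maximal.

We use a standard fact: if ${\rm rank}(A+\vare B)\le{\rm rank}\,A$ for infinitely many scalars $\vare$, then $B(\ker A)\subseteq{\rm im}\,A$. Indeed, suppose $Ah=0$ and $Bh\notin{\rm im}\,A$, and let $Ae_1,\dots,Ae_r$ be a basis of ${\rm im}\,A$. Then $(A+\vare B)e_1,\dots,(A+\vare B)e_r,Bh$ are independent for all but finitely many $\vare$. Hence, for every $F$ and $n$,
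\be\label{e:rank}
\phi_{\sigma',\tau'}(\ker\phi_{\sigma,\tau})\subseteq{\rm im}\,\phi_{\sigma,\tau}\qquad\text{for all }(\sigma',\tau')\in FS\times FT .
\ee

{\bf Step 2.} (Induction) Let $V:=S\tau+\sigma T$. We prove $\dim V_{<n}\ge\lambda n$ by induction on $n$. Let $\Lambda$ be the algebra of all $g\in E[\tv]/(\tv^n)$ with $gV_{<n}\subseteq V_{<n}$.

Suppose $\Lambda$ contains an element $g$ of order $j$ in $\tv$, where $0<j<n$. The kernel of $V_{<n}\to V_{<j}$ contains $gV_{<n}$. So $\dim V_{<n}\ge\dim V_{<j}+\dim V_{<n-j}\ge\lambda n$.

Otherwise $\Lambda$ is a field, and it embeds in $E$. An element $g\in\Lambda$ and its constant term are roots of the same separable polynomial over $E_0$, so they are equal by Hensel's lemma. Thus $\Lambda$ is an intermediate field $F$, and $V_{<n}$ is the image of $\phi_{\sigma,\tau}$ for this $F$. Let $(a,b)\in\ker\phi_{\sigma,\tau}$ and put $g:=a/\sigma=-b/\tau$ modulo $\tv^n$. For $\sigma'\in S$ and $\tau'\in T$, the elements $g\sigma\tau'=a\tau'$ and $g\sigma'\tau=-\sigma'b$ lie in $V_{<n}$ by \eqref{e:rank}. So $g\in F$. This shows that $(FS)_{<n}\tau\cap\sigma(FT)_{<n}=F\sigma\tau$, and therefore
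\[
\dim V_{<n}=\dim(FS)_{<n}+\dim(FT)_{<n}-[F:E_0].
\]
Also $\dim V_{<n}\ge\dim S_{<n}$. Now \eqref{e:Mann} completes the induction.
\end{proof}

\section{Commutator phenomena.}
Fix integers $M,k\ge1$ and a number $\delta>0$, and let $R:=\ocal/\varpi^M\ocal$. Given subgroups $S(u),T(u)$ of $R$ for $0\le u<N$, we call $g\in R$ {\em popular at $w$} if $g\in S(u)T(w-u)$ for at least $\delta N$ values of $u\in[0,w]$. For $0\le w\le N-M$, let $C(w)$ be the subgroup generated by the elements that are popular at $w$.

A flag gives rise to random subgroups as follows. For $u<N$, let $x^{u,1},\dots,x^{u,k}$ be independent samples from the conditional law of $x$ given $(x_u,L_N)$. Let $z^{u,1},\dots,z^{u,k}$ be independent samples from the conditional law of $z$ given $(z_u,P_N)$. Put
\be\label{e:labels}
\begin{split}
S(u)&:=\langle\varpi^{-u}(x^{u',i}-x)\mid u\le u'<N,\ i\le k\rangle,\\
T(u)&:=\langle\varpi^{-u}(z^{u',i}-z)\mid u\le u'<N,\ i\le k\rangle .
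\end{split}
\ee
Only the indices $u'<u+M$ contribute, and $\varpi S(u+1)\subseteq S(u)$. This section is devoted to the following inequality.

\begin{prop}\label{p:digits}
For fixed $M,k,\delta$, uniformly over all flags as $N\to\infty$,
\[
I(P_N;L_N)\ge\frac1M\,\bbe\sum_{w=0}^{N-M}\log|C(w)|-o(N).
\]
\end{prop}

\subsection{Boxes and their entropies.}
For non-negative integers with $w\le u+v$, define the {\em box}
\[
[u,v,w]:=(x_u,\,z_v,\,(y-z_vx)_w).
\]
Thus $P_n=[n,0,n]$ and $L_n=[0,n,n]$. For $u'\ge u$ and $v'\ge v$ we have
\[
y-z_{v'}x\equiv y-z_vx-(z_{v'}-z_v)x_u\pmod{\varpi^{u+v}}.
\]
This gives the first two of the following properties.
\begin{enumerate}
\item[(B1)] $[u',v',w]=([u,v,w],x_{u'},z_{v'})$. Increasing any parameter refines a box.
\item[(B2)] If $w+M\le u+v$, then $[u,v,w+M]=([u,v,w],Y)$, where the {\em block} $Y\in R$ is $\varpi^{-w}((y-z_vx)-(y-z_vx)_w)$. Replacing $(u,v)$ by $(u',v')$ translates $Y$ by a function of $[u',v',w]$.
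\item[(B3)] The involution $(x,y,z)\mapsto(z,-c,x)$ exchanges $[u,v,w]$ and $[v,u,w]$.
\end{enumerate}
Property (B3) holds since $-c-x_uz=-(y-z_vx)-z_vx_u+(z-z_v)(x-x_u)$. Put
\[
b(v;u,w):=H(z_{v+1}\mid[u,v,w]),\qquad \beta(v,w):=b(v;\max(w-v,0),w),
\]
and $\beta(v,w):=\beta(v,0)$ for $w<0$. These numbers lie in $[0,1]$. By (B1), $b$ is non-increasing in $u$ and $w$. So $\beta$ is non-increasing in $w$, and $b(v;u,w)\le\beta(v,w)$. Let
\[
\Gamma(w):=H(L_w)-\sum_{v<w}\beta(v,w).
\]
The sum lies between $H(z_w|P_w)=H(L_w|P_w)$ and $H(z_w)$. Hence $0\le\Gamma(w)\le I(P_w;L_w)$, and so
\be\label{e:Gamma}
\sum_{w=0}^{N-M}\big(\Gamma(w+M)-\Gamma(w)\big)\le M\,I(P_N;L_N).
\ee
For $0\le u\le w+M$, let $B_{u,w}:=[u,w+M-u,w]$, and let $Y_{u,w}$ be its block. For a subgroup $G$ of $R$ put $e_{u,w}(G):=H(Y_{u,w}\bmod G\mid B_{u,w})$.

\begin{lem}\label{l:chain}
Let $l\ge0$, $0=G_0\subseteq G_1\subseteq\dots\subseteq G_l\subseteq R$, and $0\le u_1\le\dots\le u_l\le w+M$. Then
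\[
\Gamma(w+M)-\Gamma(w)\ge\sum_{i=1}^l\big(e_{u_i,w}(G_{i-1})-e_{u_i,w}(G_i)\big).
\]
\end{lem}
\begin{proof}
Let $u+v+1=w+M$. The box $[u+1,v+1,w]=(B_{u+1,w},z_{v+1})$ refines $B_{u,w}$. By (B2) it determines $Y_{u+1,w}-Y_{u,w}$. Hence, for every $G$,
\begin{align*}
e_{u+1,w}(G)&\le e_{u,w}(G)+I(Y_{u+1,w};z_{v+1}\mid B_{u+1,w})\\
&=e_{u,w}(G)+b(v;u+1,w)-b(v;u+1,w+M)\\
&\le e_{u,w}(G)+\beta(v,w)-\beta(v,w+M).
\end{align*}
We use this with $G=G_{i-1}$ between $u_{i-1}$ and $u_i$, where $u_0:=0$. The sum in the lemma is then at most
\[
e_{0,w}(0)+\sum_{v<w+M}\big(\beta(v,w)-\beta(v,w+M)\big).
\]
We have $e_{0,w}(0)=H(L_{w+M}|z_{w+M},c_w)$ and $\sum_{w\le v<w+M}\beta(v,w)=H(z_{w+M}|L_w)$. So the last display equals $\Gamma(w+M)-\Gamma(w)$.
\end{proof}

\begin{lem}\label{l:defect}
For $1\le j\le N$ the following bounds hold, as do their images under {\rm(B3)}:
\begin{align}
\label{e:defect1}\sum_{u+v<N}I\big([u+M,v,u+v+M];\,z_{v+M}\mid[u,v,u+v]\big)&\ll_M N,\\
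\label{e:defect2}\sum_{0\le w<N}\ \sum_{u+v=w+M}I\big([u,v,w+M];\,z_{v+j}\mid[u,v,w]\big)&\ll_M jN.
\end{align}
\end{lem}
\begin{proof}
Put $w=u+v$. By the chain rule, a term of \eqref{e:defect1} equals
\[
\sum_{v\le v'<v+M}\big(b(v';u,w)-b(v';u+M,w+M)\big)\le\sum_{v\le v'<v+M}\big(\beta(v',w)-\beta(v',w+2M)\big).
\]
The sum of the right side over $u$ telescopes to at most $2M^2$.

A term of \eqref{e:defect2} equals $\sum_{v\le v'<v+j}(b(v';u,w)-b(v';u,w+M))$. For fixed $(u,v')$, the index $w$ lies among $j$ consecutive integers, the largest being $u+v'-M$. So the sum over $w$ is at most $M(\beta(v',u+v'-M-j)-\beta(v',u+v'))$. Summing over $u$ gives at most $M(M+j)$, and there are $O_M(N)$ values of $v'$.
\end{proof}

\subsection{Almost invariance of the blocks.}
Let $\nu_{u,w}$ be the conditional law of $Y_{u,w}$ given $B_{u,w}$; it is a random probability measure on $R$. Put $\Delta(\nu,g):=\|\nu-\nu(\cdot-g)\|_1$. This quantity is subadditive in $g$, is $2$-Lipschitz in $\nu$, and does not change when $\nu$ is translated.

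\begin{lem}\label{l:invariance}
Uniformly over all flags, and for $g\in R$ and $1\le j\le N$ in the second line,
\begin{align}
\label{e:inv1}\sum_{w\le N-M}\ \sum_{u\le w}\bbe\max_{g\in S(u)T(w-u)}\Delta(\nu_{u,w},g)&=o(N^2),\\
\label{e:inv2}\sum_{w\le N-M}\ \sum_{u\le w-j}\bbe\,|\Delta(\nu_{u,w},g)-\Delta(\nu_{u+j,w},g)|&\ll_M j^{1/2}N^{3/2}.
\end{align}
\end{lem}
\begin{proof}
Let $w=u+v$, and condition on the value of $B:=[u,v,w]$. Let $\xi,\zeta\in R$ be the classes of $\varpi^{-u}(x-x_u)$ and $\varpi^{-v}(z-z_v)$. Put $Y:=Y_{u,w}$ and $Y':=Y_{u+M,w}$. Expanding $(z_{v+M}-z_v)x$ shows that
\[
Y'=Y+\xi\zeta+\psi(\zeta)
\]
for a function $\psi:R\to R$ that depends on the value of $B$.

Suppose first that $I(\xi;\zeta,Y)=I(\zeta;\xi,Y')=0$. Then $\xi$ and $\zeta$ are independent. Given $(\xi,\zeta)=(a,b)$, the law of $Y$ is a measure $\nu_b$ that does not depend on $a$, and the law of $Y'$ does not depend on $b$. So $\nu_{b'}$ is the translate of $\nu_b$ by $a(b-b')+\psi(b)-\psi(b')$, for every possible value $a$ of $\xi$. Therefore $\nu_b$ is invariant under $(a-a')(b-b')$ for all possible values $a,a',b,b'$.

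The joint laws form a compact set, and there are finitely many $\psi$. So for every $\theta>0$ the following holds once the two mutual informations are small enough: $\Delta(\nu_b,(a-a')(b-b'))\le\theta$ whenever each of $a,a',b,b'$ has probability at least $\theta$. Here $\nu_b$ is the law of $Y$ given $\zeta=b$.

By \eqref{e:defect1} and its dual, the two mutual informations are small enough outside a proportion $o(1)$ of the choices of $(u,v)$ and of the value of $B$. Next, $B$ is a function of $(x_u,L_N)$ and also of $(z_v,P_N)$. So each sample used in $S(u)$ has the same joint law with $B$ as $x$ has, and likewise for $T(v)$ and $z$. Hence, outside an event of probability $O_{M,k}(\theta)$, the classes defined by $x$, $z$ and all these samples have conditional probability at least $\theta$. Since $B_{u,w}=(B,\zeta)$, we then have $\Delta(\nu_{u,w},g)\le\theta$ for each product $g$ of a generator of $S(u)$ and a generator of $T(v)$. Every element of $S(u)T(v)$ is a sum of at most $|R|$ such products. Letting $\theta\to0$ proves \eqref{e:inv1}.

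For \eqref{e:inv2}, compare $\nu_{u,w}$ and $\nu_{u+j,w}$ with the law of the block given the common refinement $[u+j,w+M-u,w]$. This box arises from $B_{u+j,w}$ by revealing $j$ more digits of $z$, and from $B_{u,w}$ by revealing $j$ more digits of $x$. So \eqref{e:inv2} follows from (B2), Pinsker's inequality, Cauchy--Schwarz, and \eqref{e:defect2} with its dual.
\end{proof}

\subsection{Proof of Proposition~\ref{p:digits}.}
Lemma~\ref{l:chain} requires non-random subgroups. We obtain them by conditioning on a variable of small entropy. Let $\vare>0$. In this proof $o(1)$ denotes a quantity that tends to $0$, uniformly in the flag, when first $N\to\infty$ and then $\vare\to0$. We write $\mathbf E$ for the expectation combined with the average over $0\le w\le N-M$.

{\bf Step 1.} (Boundedly many positions) Cut $[0,N)$ into consecutive intervals $J$ of $\lfloor\vare N\rfloor$ integers, and discard the remainder. For $\max J\le w$ let
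\[
r_J(w,g):=\tfrac1N\,|\{u\in J\mid g\in S(u)T(w-u)\}|.
\]
Sums over $J$ below are restricted to $\max J\le w$. If $g$ is popular at $w$, then $\sum_Jr_J(w,g)\ge\delta-\vare$. Choose $u_J\in J$ uniformly at random and apply \eqref{e:inv2} for $j\le\vare N$, together with \eqref{e:inv1}. We find a choice of the $u_J$ for which
\be\label{e:step1}
\mathbf E\sum_{g,J}r_J(w,g)\,\Delta(\nu_{u_J,w},g)=o(1).
\ee

{\bf Step 2.} (Sampling) Let $A,A'$ be independent random subsets of $[0,N)$ that contain each integer independently with probability $N^{-1/3}$. Put
\[
r'_J(w,g):=N^{-1/3}\,|\{u\in J\cap A\mid w-u\in A',\ g\in S(u)T(w-u)\}|.
\]
Over the choice of $A,A'$, this has mean $r_J(w,g)$ and variance at most $N^{-1/3}$. So we can fix $A,A'$ of size $O(N^{2/3})$ with $\mathbf E\sum_{g,J}|r'_J-r_J|=o(1)$. Let $W$ be the list of the groups $S(u)$ for $u\in A$ and $T(v)$ for $v\in A'$. Then $W$ determines every $r'_J(w,g)$, and $H(W)=O(N^{2/3})$.

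Let $\nu^W_{u,w}$ be the law of $Y_{u,w}$ given $(B_{u,w},W)$. The box $B_{u,w+M}$ refines $(B_{u,w},Y_{u,w})$. So the chain rule, applied in each class of $w$ modulo $M$, gives $\sum_wI(Y_{u,w};W|B_{u,w})\le MH(W)$ for each $u$. By Pinsker's inequality we may replace $\nu$ by $\nu^W$ in \eqref{e:step1}, and then we may replace $r$ by $r'$. Thus
\be\label{e:step2}
\mathbf E\sum_{g,J}r'_J(w,g)\,\bbe\big[\Delta(\nu^W_{u_J,w},g)\mid W\big]=o(1).
\ee

{\bf Step 3.} (Finishing the proof) For given $(w,W)$, let $g_1,\dots,g_l$ be the elements $g$ with $\sum_Jr'_J(w,g)\ge\delta/2$. With probability $1-o(1)$ they include all the elements popular at $w$. By \eqref{e:step2}, again with probability $1-o(1)$, each $g_i$ has a position $u_i\le w$ among the $u_J$ such that $\bbe[\Delta(\nu^W_{u_i,w},g_i)|W]=o(1)$. Order the $g_i$ so that the $u_i$ are non-decreasing, and let $G_i:=\langle g_1,\dots,g_i\rangle$.

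If a measure is $g_i$-invariant, then its entropy modulo $G_{i-1}$ exceeds its entropy modulo $G_i$ by $\log[G_i:G_{i-1}]$. By continuity this holds up to $o(1)$ for almost invariant measures. We apply Lemma~\ref{l:chain} to the flag conditioned on $W$, whose function $\Gamma$ we denote by $\Gamma^W$. It gives
\[
\Gamma^W(w+M)-\Gamma^W(w)\ge\log|G_l|-o(1)\ge\log|C(w)|-o(1).
\]
In the exceptional cases the left side is non-negative and $\log|C(w)|\le M$. Now we sum over $w$, and use \eqref{e:Gamma} and $I(P_N;L_N|W)\le I(P_N;L_N)+H(W)$.\qed

\section{Getting a large product of digit groups.}
For a subgroup $S$ of $R$, let $\overline S$ be its image in $\ocal/\varpi\ocal$. The next proposition involves no randomness.

\begin{prop}\label{p:product}
Let $\lambda<\kappa_K(s,\mu)$. There are $M\ge1$ and $\delta>0$ such that the following holds for large $N$. Let $S(u),T(u)$, for $0\le u<N$, be subgroups of $R=\ocal/\varpi^M\ocal$ with $\varpi S(u+1)\subseteq S(u)$. Suppose that for all $n\le N$,
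\[
\sum_{u<n}\log|\overline S(u)|\ge sn-\delta N,\qquad\sum_{u<n}\log|\overline T(u)|\ge\mu n-\delta N.
\]
Then $\sum_{w=0}^{N-M}\log|C(w)|\ge\lambda MN$.
\end{prop}

We fix $s'<s$, $\mu'<\mu$ and $\lambda'>0$ with $\lambda<\lambda'<\kappa':=\kappa_K(s',\mu')$. In characteristic $p$ we take $M=1$. In characteristic zero $M$ is chosen in Section~\ref{ss:char0}, in terms of $K$ and these numbers only. We write $f:=[\f:\mathbb F_p]$.

\subsection{Reduction to exact inclusions.}
We use Green's removal lemma \cite[Theorem 1.5]{Gr} in the following form. If three subsets of $[0,N)$ contain at most $\delta N^2$ solutions of $u+v=w$, then all the solutions can be destroyed by deleting at most $\rho N$ elements from each set, where $\rho\to0$ as $\delta\to0$. We may assume $\rho\ge\delta$.

For each $(a,b)\in R^2$ we apply this to $\{u\mid a\in S(u)\}$, $\{v\mid b\in T(v)\}$ and $\{w\le N-M\mid ab\notin C(w)\}$. We get a set $D$ of $O_M(\rho N)$ integers such that $S(u)T(v)\subseteq C(u+v)$ whenever $u,v,u+v\notin D$ and $u+v\le N-M$. For $w\in D$ we replace $C(w)$ by $R$, which changes the sum to be estimated by $O_M(\rho N)$. If $u<M$ or $[u-M,u]$ meets $D$, we replace $S(u)$ and $T(u)$ by $0$. The original groups satisfy $\varpi^rS(u)\subseteq S(u-r)$, so the new ones satisfy
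\be\label{e:exact}
\varpi^rS(u)T(v)\subseteq C(u+v-r)\qquad(0\le r\le M).
\ee

Let $u_0$ minimize $\sum_{u<n}\log|\overline S(u)|-s'n$ over $0\le n\le N$, and define $v_0$ in the same way from $T$ and $\mu'$. Both are $O(\rho N)$, with a constant depending on $M$, $s-s'$ and $\mu-\mu'$. Also $u_0\ge M$. We shift the indices of $S$, $T$ and $C$ by $u_0$, $v_0$ and $u_0+v_0$. With $N':=N-M-u_0-v_0$, the inclusion \eqref{e:exact} now holds for $u,v\ge0$ with $u+v<N'$, and
\be\label{e:Schn}
\sum_{u<n}\log|\overline S(u)|\ge s'n,\qquad\sum_{u<n}\log|\overline T(u)|\ge\mu'n\qquad(n\le N').
\ee
It suffices to prove $\sum_{-M\le w<N'}\log|C(w)|\ge\lambda''MN'$ for some $\lambda''>\lambda$ that is independent of $\delta$, and then to take $\delta$ small.

\subsection{Positive characteristic.}
Here $R=\f$. Let $S:=\bigoplus S(u)\tv^u$ and $T:=\bigoplus T(u)\tv^u$ in $\f[\tv]/(\tv^{N'})$. Both contain units, by \eqref{e:Schn}. Let $F\subseteq\f$ have degree $h$ over $\mathbb F_p$, and put $n':=fn/h$. The dimensions of $(FS)_{<n}$ and $(FT)_{<n}$ over $\mathbb F_p$ are multiples of $h$. So \eqref{e:Schn} gives
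\[
\dim(FS)_{<n}+\dim(FT)_{<n}-h\ge h(\lceil s'n'\rceil+\lceil\mu'n'\rceil-1)\ge\kappa'fn,
\]
because $n'\in\ncal(K)$. By Theorem~\ref{t:Mann} and \eqref{e:exact}, $\sum_{0\le w<N'}\log|C(w)|\ge\kappa'N'$.

\subsection{Characteristic zero.}\label{ss:char0}
Let $d=ef=[K:\bbq_p]$, so that $q=p^d$. For a $\bbz_p$-submodule $V$ of $K$, let $\gr_nV\subseteq\f$ be the reduction of $\pfr^{-n}V\cap\ocal$ modulo $\pfr$. If $V$ is a $\bbq_p$-subspace, then $\dim_{\mathbb F_p}\gr_nV$ has period $e$ in $n$, and its sum over a period is $\dim V$. Fix an integer $m$ with $(m-2)(s'+\mu'-\lambda')\ge5$, and let $M>m$.

{\bf Step 1.} (Subspaces) Choose elements of $S(u)$ that reduce to a basis of $\overline S(u)$, lift them to $\ocal$, and let $V(u)$ be the $\bbq_p$-span of the lifts. Then $\dim V(u)=d\log|\overline S(u)|$, and $V(u)\cap\ocal$ maps into $S(u)$. Define $U(v)$ from $T(v)$ in the same way.

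By \eqref{e:Schn}, $\dim V(0)\ge s'd$ and $\dim U(0)\ge\mu'd$. We apply Theorem~\ref{t:Mann} to $K/\bbq_p$ with $N=1$. For any subspaces $V,U$ satisfying these two bounds, it gives non-zero $\sigma\in V$ and $\tau\in U$ with $\dim(\sigma^{-1}V+\tau^{-1}U)\ge\kappa'd$. So there are an integer $c_0\ge0$ and a subspace of $\sigma^{-1}V\oplus\tau^{-1}U$, of dimension at least $\kappa'd$, on which
\be\label{e:lower}
|a-b|\ge|p|^{c_0}\|(a,b)\|,\qquad\text{where }\|(a,b)\|:=\max(|a|,|b|).
\ee
This property persists when $(V,U)$ is perturbed slightly and $\sigma,\tau$ and the subspace are moved with it. Grassmannians over $\bbq_p$ are compact, so $c_0$ can be chosen independently of $(V,U)$.

Take such $\sigma,\tau$ for $(V(0),U(0))$, scaled so that $|p|<|\sigma|,|\tau|\le1$. Replace every $V(u)$ by $\sigma^{-1}V(u)$ and every $U(v)$ by $\tau^{-1}U(v)$. Let $\widetilde C(w)\subseteq\ocal$ be the preimage of $C(w)$, and put $\Lambda(w):=(p^m\sigma\tau)^{-1}\widetilde C(w-m)$. By \eqref{e:exact},
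\be\label{e:Lambda}
(V(i)\cap\ocal)(U(j)\cap\ocal)\subseteq\Lambda(w)\qquad\text{if }w-m\le i+j\le w<N'.
\ee

{\bf Step 2.} (The transform) Any two ultrametric norms on a finite-dimensional $\bbq_p$-space have a common orthogonal basis \cite[Chapter II, \S1]{We}. We apply this on $V(i)\oplus U(i)$ to the norms $\|(a,b)\|$ and $\max(|a-b|,|\pfr p^{c_0}|\,\|(a,b)\|)$. We sort the basis vectors according to whether they satisfy \eqref{e:lower}. This gives a decomposition
\[
V(i)\oplus U(i)=X^+(i)\oplus X^-(i)
\]
such that \eqref{e:lower} holds on $X^+(i)$ and fails at every non-zero vector of $X^-(i)$. In particular $|a|=|b|$ on $X^-(i)$. Put
\[
V'(i):=\{a-b\mid(a,b)\in X^+(i)\},\qquad U'(i):=\{b\mid(a,b)\in X^-(i)\}.
\]
Then $\dim V'(i)+\dim U'(i)=\dim V(i)+\dim U(i)$. The subspace found in Step 1 meets $X^-(0)$ trivially, so $\dim V'(0)\ge\kappa'd$. The vector $(1,1)$ violates \eqref{e:lower}, so $U'(0)\ne0$.

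{\bf Claim.} {\em Let $w-m\le i+j\le w<N'$. Let $g\in V'(i)$ and $h\in U'(j)$ satisfy $0<|gh|\le|p|^{c_0+2}$. Then there is $g'\in\Lambda(w)$ with $|gh-g'|<|gh|$.}

{\em Proof of Claim.} Write $g=a_1-b_1$ and $h=b_2$, where $(a_1,b_1)\in X^+(i)$ and $(a_2,b_2)\in X^-(j)$. After multiplying $g$ and $h$ by powers of $p$, we may assume that both vectors have norm in $(|p|,1]$. Then $|gh|>|p|^{c_0+2}$, so the original product is a $\bbz_p$-multiple of the new one. We have
\[
gh=(a_1b_2-a_2b_1)+(a_2-b_2)b_1.
\]
The first term lies in $\Lambda(w)$ by \eqref{e:Lambda}. The second has absolute value less than $|p|^{c_0}|b_2|\,\|(a_1,b_1)\|\le|gh|$. This proves the claim.

{\bf Step 3.} (Passing to the graded ring) For $0\le n<eN'$ let
\[
S_n:=\gr_nV'(\lfloor n/e\rfloor),\qquad T_n:=\gr_nU'(\lfloor n/e\rfloor).
\]
For $n<e(m-1)$ we enlarge $S_n$ by adding $\gr_nV'(0)$. Put
\[
G_n:=\sum_{n'+n''=n}S_{n'}T_{n''},\qquad\gamma(w):=\sum_{ew\le n<e(w+1)}\dim_{\mathbb F_p}G_n .
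\]
If $\lfloor n/e\rfloor=w$, then $G_n$ is spanned by leading coefficients of products $gh$ of valuation $n$, where $g\in V'(i)$, $h\in U'(j)$ and $w-m\le i+j\le w$. By the Claim, $\gr_{n'}\Lambda(w)$ contains a scalar multiple of $G_n$ for every $n'\ge e(c_0+2)$ congruent to $n$ modulo $e$. The valuation of $p^m\sigma\tau$ is less than $e(m+2)$. Counting the graded pieces of $\widetilde C(w-m)$ in degrees from $e(m+c_0+4)$ to $eM-1$, we get
\be\label{e:count}
d\log|C(w-m)|\ge(M-m-c_0-4)\,\gamma(w).
\ee

{\bf Step 4.} (Finishing the proof) The periodic sequence $\dim\gr_nV'(0)$ has mean at least $\kappa'f$. Starting at a suitable $n_1\in[0,e)$, all its partial averages are therefore at least $\kappa'f$. Choose $n_2\in[0,e)$ with $T_{n_2}\ne0$. In $\f[\tv]/(\tv^{e(N'-2)})$ consider
\[
S:=\bigoplus_{n\ge0}S_{n_1+n}\tv^n,\qquad T:=\bigoplus_{n\ge0}T_{n_2+n}\tv^n .
\]
Both contain units. For $n\le e(m-2)$ we have $\dim S_{<n}\ge\kappa'fn$. For larger $n$, by \eqref{e:Schn} and the choice of $m$,
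\begin{align*}
\dim S_{<n}+\dim T_{<n}-f&\ge\sum_{1\le i<\lfloor n/e\rfloor}(\dim V(i)+\dim U(i))-d\\
&\ge(s'+\mu')fn-5d\ \ge\ \lambda'fn .
\end{align*}
Theorem~\ref{t:Mann} for $\f/\mathbb F_p$ now gives $\sum_{0\le w<N'}\gamma(w)\ge\lambda'd(N'-2)$. We choose $M$ so large that $\lambda'(M-m-c_0-4)>\lambda M$. Then \eqref{e:count} finishes the proof of Proposition~\ref{p:product}.\qed

\subsection{Proof of Theorem~\ref{t:info}.}
Take $M$ and $\delta$ from Proposition~\ref{p:product}, for an exponent strictly between $\lambda$ and $\kappa_K(s,\mu)$. Define $S(u)$ and $T(u)$ by \eqref{e:labels}. Let $h_u$ be the entropy of the conditional law of $x_{u+1}$, given the observed value of $(x_u,L_N)$.

The variables $\iota(x_{u+1}|x_u,L_N)-h_u$ are martingale differences of bounded variance. By Doob's inequality, with probability $1-o(1)$ we have $\sum_{u<n}h_u=\iota(x_n|L_N)+o(N)$ for all $n\le N$.

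With probability at least $1-q(1-\theta)^k$, the $k$ samples at level $u$ show every digit whose conditional probability is at least $\theta$. In that case the conditional law gives mass at least $1-q\theta$ to one coset of $\overline S(u)$. Hence $\bbe\max(h_u-\log|\overline S(u)|,0)\to0$ uniformly as $k\to\infty$. The same statements hold for $z$ and $T$.

So if $k$ is large and $\eta$ is small, the hypotheses of Proposition~\ref{p:product} hold with probability as close to $1$ as we wish. Proposition~\ref{p:digits} now gives the theorem.\qed

\section{Getting the sharp exponent.}
\subsection{Proof of Theorem~\ref{t:discrete}.}
Suppose that the theorem fails for some $\vare$ along a sequence with $N\to\infty$ and $\eta\to0$. From now on we count levels in powers of $\varpi$, and again write $N$ for the top level. This changes all counts by bounded factors. Choose $(z,c)\in\lcal$ uniformly, and then $x\in X_{z,c}$ uniformly. Lifting to $\ocal$ gives a flag.

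{\bf Step 1.} (Regularization) Consider the $O(N^{3/10})$ boxes whose parameters are multiples of $\lceil N^{9/10}\rceil$ and are at most $N+\lceil N^{9/10}\rceil$. By pigeonholing, there is an event of probability $q^{-o(N)}$ on which the integer part of $\iota$ is constant for each of them. We condition the flag on this event.

Every box $B$ with parameters at most $N$ is refined by one of these boxes, with $q^{o(N)}$ possibilities for the refinement. So $B$ now takes at most $q^{H(B)+o(N)}$ values, each with probability at most $q^{-H(B)+o(N)}$. By a union bound, with probability $1-o(1)$,
\be\label{e:regular}
\iota(B)=H(B)+o(N)\qquad\text{for all such boxes }B.
\ee
Conditioning multiplies probabilities by at most $q^{o(N)}$, and $H(L_N)\le\log|\lcal|$. So the hypotheses give, for $n\le N$,
\[
H(L_n)\ge tn-o(N),\qquad H(x_n|L_N)\ge sn-o(N),\qquad H(x_N|L_N)\ge\log m-o(N).
\]
Write $I(n):=I(P_n;L_n)$ and $\chi:=\chi_K(s,t)$. Since $H(P_N)=I(N)+H(x_N|L_N)$, our assumption gives $I(N)\le(\chi-\vare/2)N$.

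{\bf Step 2.} (Choice of scales) Fix $\max(0,\chi-\vare/2)<\lambda<\lambda'<\chi$, and let $\mu:=\min(1,t-\lambda')$. By \eqref{e:chi-kappa} and $\kappa_K(s,1)=1$, we have $\kappa_K(s,\mu)\ge\chi>\lambda'$.

Let $n_1$ minimize $I(n)-\lambda n$ on $[0,N]$. Then $n_1\gg N$ and $I(n_1)\le\lambda n_1$. Hence
\[
H(z_{n_1}|P_{n_1})=H(L_{n_1})-I(n_1)\ge(t-\lambda)n_1-o(N).
\]
Let $n_0$ minimize $H(z_n|P_{n_1})-\mu n$ on $[0,n_1]$. The minimum is at most $0$. The value at $n_1$ is at least $(\lambda'-\lambda)n_1-o(N)$, and the function is $1$-Lipschitz. So $N^*:=n_1-n_0\gg N$, and
\be\label{e:sun}
H(z_{n_0+n}\mid z_{n_0},P_{n_1})\ge\mu n\qquad(0\le n\le N^*).
\ee

{\bf Step 3.} (Rescaling) Given $L_{n_0}$, consider the flag
\[
(x^*,y^*,z^*):=\big(x,\ \varpi^{-n_0}(y-z_{n_0}x-c_{n_0}),\ \varpi^{-n_0}(z-z_{n_0})\big).
\]
Its box $[u,v,w]$, together with $L_{n_0}$, is the box $[u,n_0+v,n_0+w]$ of the original flag. In particular $(L^*_{N^*},L_{n_0})=L_{n_1}$, and $(P^*_{N^*},L_{n_0})$ is a function of $(P_{n_1},z_{n_0})$. So for $n\le N^*$,
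\[
H(x^*_n|L^*_{N^*},L_{n_0})\ge sn-o(N),\qquad H(z^*_n|P^*_{N^*},L_{n_0})\ge\mu n,
\]
the second bound by \eqref{e:sun}. Each of these entropies is a difference of entropies of boxes. So by \eqref{e:regular} the hypotheses of Theorem~\ref{t:info} hold at level $N^*$, for a set of values of $L_{n_0}$ of probability $1-o(1)$. Therefore
\begin{align*}
I(n_1)&=I(P_{n_1};L_{n_0})+I(P_{n_1};L_{n_1}|L_{n_0})\\
&\ge I(n_0)+I(P^*_{N^*};L^*_{N^*}|L_{n_0})\ \ge\ I(n_0)+(\lambda'-o(1))N^*.
\end{align*}
Since $\lambda'>\lambda$, this contradicts the choice of $n_1$.\qed

\subsection{Proof of Theorem~\ref{t:main}: the lower bound.}
Let $E$ be an $(s,t)$-Furstenberg set, and let $s'<s$ and $t'<t$. We exchange and rescale the coordinates if necessary, and pass to a subfamily of the lines. We may then assume that the lines are $y=zx+c$, where $(z,c)$ ranges over a subset of $\ocal^2$ of positive $t'$-dimensional Hausdorff content. We may also assume that the sets $\{x\in\ocal\mid(x,zx+c)\in E\}$ have $s'$-dimensional content bounded below.

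Cover $E\cap\ocal^2$ by balls, $m_N$ of which have radius $|\f|^{-N}$, where $N\ge N_0$. Since $\sum N^{-2}<\infty$, there are an $N\ge N_0$ and a set of lines of content $\gg N^{-2}$, on each of which the balls of radius $|\f|^{-N}$ cover a set of content $\gg N^{-2}$.

A set of $s'$-dimensional content $\gg N^{-2}$ contains an $(s',\eta)$-set modulo $\pfr^N$ when $N$ is large. To see this, take a maximal subset $X$ of its image with at most $\lceil|\f|^{s'(N-n)}\rceil$ elements in each class modulo $\pfr^n$, for all $n\le N$. By maximality the set is covered by disjoint classes in which this bound is attained. Hence $|X|\gg N^{-2}|\f|^{s'N}$, and $X$ is an $(s',\eta)$-set. The same applies to the set of lines.

Theorem~\ref{t:discrete} now gives $m_N\ge|\f|^{(s'+\chi_K(s',t')-2\vare)N}$ if $N_0$ is large. So $\dim E\ge s'+\chi_K(s',t')-2\vare$. We let $\vare\to0$, $s'\to s$ and $t'\to t$.\qed

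\subsection{Proof of Theorem~\ref{t:main}: the examples.}\label{ss:examples}
We use repeatedly that a finite-dimensional vector space over a local field contains compact sets of any prescribed smaller dimension whose Hausdorff and box dimensions agree. Such sets are obtained by restricting digits. If $\chi_K(s,t)=t$, we take the product of two such subsets of $K$, of dimensions $s$ and $t$, together with the horizontal lines. In the remaining case we use the next lemma.

\begin{lem}\label{l:examples}
Suppose $\kappa_K(s,\mu)\le\gamma\le1$. There are compact sets $X,Z,C\subseteq\ocal$, of Hausdorff dimensions at least $s,\mu,\gamma$, with the following property. Along a sequence of levels $N$, the set $X$ meets at most $q^{(s+o(1))N}$ classes modulo $\varpi^N$, and the set $\{zx+c\mid x\in X,z\in Z,c\in C\}$ meets at most $q^{(\gamma+o(1))N}$ classes.
\end{lem}
\begin{proof}
Suppose first that $(a+j-1)/n\le\gamma$, where $a=\lceil ns\rceil$, $j=\lceil n\mu\rceil$ and $n=[K:F]$. Write $K=F(\theta)$; in characteristic $p$ we take $F=\f((\pfr^n))$ and $\theta=\pfr$. With the notation of \eqref{e:Va}, let $X\subseteq V_a\cap\ocal$ have dimension $s$, and let $Z:=V_j\cap\ocal$. Let $C:=(V_{a+j-1}\cap\ocal)+C'$, where $C'\subseteq\ocal$ has dimension $\gamma-(a+j-1)/n$ and lies in an $F$-complement of $V_{a+j-1}$. Then $zx+c\in C$ in all cases.

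Otherwise $s+\mu\le\gamma$, and we adapt Wolff's construction \cite{Wo}. In characteristic $p$ we expand in base $\varpi$ with digits in $\f$. In characteristic zero, Krasner's lemma gives $K=\bbq_p(\theta)$, where $\theta$ is a root of a monic polynomial of degree $d$ over $\bbz$. We then expand the elements of $\bbz_p[\theta]$ in base $p$, with digits $\sum_{i<d}a_i\theta^i$, $0\le a_i<p$.

Fix integers $N_i$ with $N_{i+1}/N_i\to\infty$. Let $D_a$ be the set of elements whose digits vanish in all the ranges $[aN_i,N_i)$. At least $(a-o(1))n$ of the first $n$ digits are free, so $\dim D_a\ge a$. Take $X:=D_s$, $Z:=D_\mu$ and $C:=D_\gamma$. Modulo $\varpi^{N_i}$, each $zx+c$ is a polynomial in $\pfr$ of degree at most $\gamma N_i+O(1)$ in characteristic $p$. In characteristic zero it is an element of $\bbz[\theta]$ with coordinates $O(p^{\gamma N_i})$. In both cases there are $O(q^{\gamma N_i})$ classes.
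\end{proof}

Suppose $\gamma:=\chi_K(s,t)<t$. Then $\gamma=\max(\kappa_K(s,\mu),t-\mu)$ for some $\mu$, by \eqref{e:chi-kappa}; one can take $\mu=(t-s)/2$ or $\mu=j/n$, according to the term that gives the minimum. Take $X,Z,C$ from Lemma~\ref{l:examples}. The lines $y=zx+c$ with $(z,c)\in Z\times C$ form a family of dimension at least $\mu+\gamma\ge t$. So
\[
E:=\{(x,zx+c)\mid x\in X,\ z\in Z,\ c\in C\}
\]
is an $(s,t)$-Furstenberg set. Its lower box dimension, and hence its Hausdorff dimension, is at most $s+\gamma$. This completes the proof of Theorem~\ref{t:main}.\qed

In these examples every line carries the same set $X$. Reducing them modulo $\varpi^N$ therefore also shows that Theorem~\ref{t:discrete} and both parts of Corollary~\ref{c:proj} are sharp.

\end{document}
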